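\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\act}{\curvearrowright}
\newcommand{\sd}{\bigtriangleup}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}

\title{Group extensions that are direct products in orbit equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be an infinite normal subgroup of a countable group $G$.
We show that $G$ is orbit equivalent to $\Z\times G/N$, compatibly with the maps onto $G/N$, if and only if $G$ has a measure-preserving action with F\o lner sets that the orbits of $N$ visit only finitely often.
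As applications, we characterize the countable groups measure equivalent to a braid group on at least four strands, and the central extensions whose 2-cocycle becomes a coboundary over some probability-measure-preserving action.
We also give a negative answer to a question of Kida on stability of central extensions of equivalence relations.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Dye \cite{dye} and Ornstein-Weiss \cite{ow}, all ergodic, free and probability-measure-preserving (p.m.p.)\ actions of infinite amenable groups generate one and the same equivalence relation, denoted by $\calr_0$.
This paper concerns the relative form of this phenomenon.
Let
\begin{equation}\label{ext}
1\to N\to G\stackrel{q}{\to}\Gamma \to 1
\end{equation}
be an exact sequence of countable groups with $N$ infinite.
We call it \textit{measurably trivial} if $G$ and $\Z\times \Gamma$ have ergodic, free and p.m.p.\ actions on one space $(Y, \mu)$, with the same orbits, such that $gy=(j, \gamma)y$ implies $q(g)=\gamma$.
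Which extensions are measurably trivial?

When $G$ is amenable, all of them are, by the classification of normal subrelations of $\calr_0$ (see \cite{fsz}).
Beyond this case, earlier work deals mainly with central $N$.
Following Jones-Schmidt \cite{js}, an equivalence relation or a groupoid is called \textit{stable} if it is isomorphic to its direct product with $\calr_0$.
For central $N$, Kida \cite{kida-srt}, \cite{kida-sce} proved that $G$ has an ergodic, free and stable p.m.p.\ action if and only if $\Gamma$ has one or the pair $(G, N)$ fails property (T).
His constructions split off a copy of $\calr_0$, but they do not identify the other factor with an action of $\Gamma$, and they do not remove the 2-cocycle of the extension.
He removed it when $\Gamma$ is treeable (\cite{kida-sp}; see also \cite{dt} for surface groups).
Our main theorem settles the general case.

For a measure-preserving action of $G$ on a $\sigma$-finite measure space $(\Omega, \nu)$, a \textit{F\o lner sequence} is a sequence of sets $E_k$ of finite positive measure with $\nu(gE_k\sd E_k)/\nu(E_k)\to 0$ for any $g\in G$.
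We call a set $E\subset \Omega$ \textit{$N$-transient} if $\{\, h\in N\mid h\omega \in E\,\}$ is finite for a.e.\ $\omega\in\Omega$.
We let $G\ltimes N$ act on the set $N$, with $G$ acting by conjugation and $N$ by translation, and call this action \textit{amenable} if it has an invariant mean.

\begin{thm}\label{thm-main}
For the extension \eqref{ext}, the following conditions are equivalent:
\begin{enumerate}
\item[(a)] The extension is measurably trivial.
\item[(b)] Some measure-preserving action of $G$ on a $\sigma$-finite measure space has a F\o lner sequence consisting of $N$-transient sets.
\item[(c)] For any finite $F\subset G$ and any $\varepsilon >0$, there is a random partition of $G$, whose law is invariant under left translation, such that each $g\in F$ lies in the piece of $e$ with probability more than $1-\varepsilon$, and each piece meets each coset of $N$ in a finite set.
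\item[(d)] The action $G\ltimes N\act N$ is amenable, and there are a p.m.p.\ action $\Gamma \act X$ and a cocycle $\chi \colon \Gamma \times X\to G$ with $q(\chi(\gamma, x))=\gamma$.
\end{enumerate}
\end{thm}

The main point is that the approximate conditions (b) and (c) imply the exact condition (a).
Monod-Shalom \cite{ms} gave conditions under which measure equivalence passes to quotients by amenable normal subgroups, and Kida \cite{kida-mcg} proved that mapping class groups are superrigid for measure equivalence.
These methods give necessary conditions for a group to be measure equivalent to $\Z\times \Gamma$.
Theorem \ref{thm-main} supplies the matching sufficient condition.

\begin{thm}\label{thm-me}
The following assertions hold:
\begin{enumerate}
\item[(i)] Suppose that $N$ is amenable and $\Gamma$ is acylindrically hyperbolic in \eqref{ext}.
Then $G$ is measure equivalent to $\Z\times \Gamma$ if and only if conditions {\rm (a)--(d)} hold.
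\item[(ii)] Let $S$ be an orientable surface of genus $g$ with $p$ punctures, where $3g+p\geq 5$, and let $M$ be the automorphism group of its curve complex.
A countable group is measure equivalent to $\Z\times \Mod(S)$ if and only if it is an extension \eqref{ext} of a finite index subgroup $\Gamma$ of $M$ satisfying conditions {\rm (a)--(d)}.
\end{enumerate}
\end{thm}

For $n\geq 4$, the braid group $B_n$ is commensurable with $\Z\times \Mod(S)$, where $S$ is the sphere with $n+1$ punctures.
Assertion (ii) therefore describes the whole measure equivalence class of $B_n$.
Two special cases of Theorem \ref{thm-main} deserve separate mention.

\begin{cor}\label{cor}
For the extension \eqref{ext}, the following assertions hold:
\begin{enumerate}
\item[(i)] Suppose that $N$ is central.
The 2-cocycle of the extension is a coboundary on the orbit equivalence relation $\calr$ of some ergodic, free and p.m.p.\ action of $\Gamma$ if and only if condition {\rm (b)} holds.
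In that case, $\calr \times \calr_0$ is generated by a free p.m.p.\ action of $G$.
\item[(ii)] Suppose that the sequence splits or that $\Gamma$ has a free, p.m.p.\ and treeable action.
Then the extension is measurably trivial if and only if the action $G\ltimes N\act N$ is amenable.
\end{enumerate}
\end{cor}

The amenability condition in assertion (ii) defines Tucker-Drob's inner radical \cite{td}, and it was singled out in \cite[Remark 1.4]{kida-sce} as a natural weakening of centrality.
For a wreath product $G=(\bigoplus_V\Z/2\Z)\rtimes \Gamma$ with $V$ infinite, it is the extensive amenability of the action $\Gamma \act V$ (\cite{jmms}).
Hence, if $\Gamma$ is acylindrically hyperbolic, this wreath product is measure equivalent to $\Z\times \Gamma$ exactly when $\Gamma \act V$ is extensively amenable.

Condition (b) can often be checked with Hilbert spaces.

\begin{thm}\label{thm-hil}
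The following assertions hold:
\begin{enumerate}
\item[(i)] If $G$ has a real conditionally negative definite function $\psi$ with $\sum_{h\in N}e^{-t\psi(h)}<\infty$ for any $t>0$, then \eqref{ext} is measurably trivial.
\item[(ii)] Let $b$ be a 1-cocycle for a unitary representation $\pi$ of $\Gamma$.
A central extension of $\Gamma$ by $\Z$ is measurably trivial if its class in $H^2(\Gamma, \R)$ is represented by $(\gamma, \delta)\mapsto \mathrm{Im}\langle b(\gamma), \pi(\gamma)b(\delta)\rangle$.
\item[(iii)] Let $H$ be a connected semisimple Lie group with infinite center $N$, and let $G$ be a lattice of $H$ containing $N$.
Then \eqref{ext} is measurably trivial if and only if any simple factor of $H$ with infinite center is locally isomorphic to $SU(n, 1)$ for some $n\geq 1$.
\end{enumerate}
\end{thm}

In particular, a lattice in the universal cover of $SU(n, 1)$ is measure equivalent to the product of $\Z$ and a lattice in $SU(n, 1)$.
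For $n=1$ this is covered by \cite{kida-sp}.
For $n\geq 2$ one could also approach it through the cup product description of the K\"ahler class of certain arithmetic ball quotients (\cite{st}); our proof uses no arithmetic.

Finally, Kida asked in \cite[Remark 1.3]{kida-sce} whether his stability theorem extends from 2-cocycles of groups to arbitrary 2-cocycles of stable equivalence relations.
It does not.

\begin{thm}\label{thm-q}
There exist an ergodic, p.m.p.\ and stable equivalence relation $\calr$ and a 2-cocycle $\sigma \in Z^2(\calr, \Z/2\Z)$ with the following property:
For any p.m.p.\ action of $\calr$, with associated equivalence relation $\tilde{\calr}$, the central extension of $\tilde{\calr}$ defined by $\sigma$ is not stable.
\end{thm}

\begin{rem}
To prove that (b) implies (a), we cut the orbits of $N$ into nested finite tiles and place the tiles in intervals of $\Z$, as in the proof of Dye's theorem.
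An element of $G$ matches the tiles of two orbits only approximately, and yet most tiles must receive exactly the same position in both.
We therefore assign positions by a random greedy rule that is insensitive to small changes of its input.
Such rules are familiar in computer science as hashing with low switching cost (see \cite{bkptw}), and the labels in Lemma \ref{lem-label} are a Poisson version of Broder's min-wise hashing \cite{broder}.
\end{rem}

Section \ref{sec-pre} contains terminology and the lemma on the greedy rule.
Theorem \ref{thm-main} and Corollary \ref{cor} are proved in Section \ref{sec-main}, and the other three theorems in Sections \ref{sec-me}--\ref{sec-q}.
All measure spaces are standard, and null sets are ignored.

\section{Preliminaries}\label{sec-pre}

\subsection{Transient sets and finite subrelations}

Let $G\act (\Omega, \nu)$ be a measure-preserving action.
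A \textit{fundamental domain} for $N$ is a set $D$ with $\Omega =\bigsqcup_{h\in N}hD$.
If it exists, then any set $E$ of finite measure is $N$-transient, because $\int_D\sum_{h\in N}1_E(h\omega)\, d\nu(\omega)=\nu(E)$.
Since $N$ is normal, $G$-translates of $N$-transient sets are $N$-transient.

Let $G\act (Y, \mu)$ be a p.m.p.\ action and $c\colon G\times Y\to \Z$ a cocycle.
The \textit{skew product} is the action of $G$ on $Y\times \Z$ given by $g(y, j)=(gy, j+c(g, y))$.
By dominated convergence, the sets $Y\times \{ 1, \ldots, k\}$ form a F\o lner sequence for it.

Suppose that a subset $A\subset Y$ is measurably partitioned into finite sets, each contained in a $G$-orbit.
The set of pieces carries a measure $dP$ such that $\int_Af\, d\mu =\int \sum_{y\in P}f(y)\, dP$.
A measurable injection between sets of pieces preserves this measure if it keeps each piece in its $G$-orbit.
Averaging over the pieces is the conditional expectation onto the functions constant on pieces.

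\subsection{Stable assignments}

\begin{lem}\label{lem-hash}
Let $V$ be a finite set, $D\geq 0$ an integer and $\lambda >1$.
There is a random family of injections $\phi_I\colon I\to \{ 1, \ldots, D\}$, indexed by the subsets $I\subset V$ with $\lambda |I|\leq D$, such that for any two such subsets $I$, $J$, we have
\[\mathbb{E}\, |\{\, v\in I\cap J\mid \phi_I(v)\neq \phi_J(v)\,\}|\leq \frac{|I\sd J|}{\lambda -1}.\]
\end{lem}

\begin{proof}
Fix a linear order on $V$.
Independently for each $v\in V$, choose a uniformly random ranking of the slots $1, \ldots, D$.
To define $\phi_I$, serve the elements of $I$ in increasing order, giving each the highest ranked slot that is still free.

We first assume $J=I\setminus \{ v_0\}$.
The elements preceding $v_0$ receive the same slots in the two runs.
We claim that when $v>v_0$ is about to be served, the sets of free slots for $I$ and $J$ have the form $A$ and $A\sqcup \{ a\}$, respectively.
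This holds for the first such $v$.
If $v$ prefers some slot of $A$ to $a$, then it takes the same slot in both runs.
Otherwise it takes $a$ in the run for $J$ and some $a'\in A$ in the run for $I$, and the free sets become $A\setminus \{ a'\}$ and $A$.
The claim follows by induction.

The pair $(A, a)$ is independent of the ranking of $v$.
Given this pair, the second case thus has probability $1/(|A|+1)$, and $|A|\geq D-|I|\geq (\lambda -1)|I|$.
Summing over $v$, we obtain the bound $1/(\lambda -1)$.
For general $I$ and $J$, pass from $I$ to $I\cap J$ and then to $J$, changing one element at a time.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

We assume condition (b) and deduce condition (a).
The other implications are proved at the end of the section.

\begin{lem}\label{lem-label}
There exist a free p.m.p.\ action $G\act (Y, \mu)$, under which $N$ is ergodic, and measurable maps $u_k$, $k\in \N$, from $Y$ into standard Borel spaces such that:
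\begin{enumerate}
\item[(1)] The map $u_{k+1}$ is a function of $u_k$.
\item[(2)] For any $g\in G$ and a.e.\ $y$, we have $u_k(gy)=u_k(y)$ for all large $k$.
\item[(3)] The set $T_k(y)=\{\, y'\in Ny\mid u_k(y')=u_k(y)\,\}$ is finite for a.e.\ $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(\Omega, \nu)$ and $(E_k)_k$ be given by condition (b).
Passing to a subsequence and to an invariant subset, we may assume that $\sum_k\nu(gE_k\sd E_k)/\nu(E_k)<\infty$ for any $g\in G$ and that $\Omega =\bigcup_kGE_k$.
Then $\Omega$ is covered by countably many $N$-transient sets.
Since $N$ is infinite, Poincar\'e recurrence shows that $\Omega$ has no $N$-invariant subset of finite positive measure.

Let $G$ act on $\Omega \times [0, \infty)$ through the first coordinate, and let $(Y, \mu)$ be the Poisson suspension, with intensity the product of $\nu$ and the Lebesgue measure.
There is again no $N$-invariant set of finite positive measure in $\Omega \times [0, \infty)$, and hence $N$ is ergodic on $Y$.
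Almost surely, the points of a configuration $y$ have distinct second coordinates.
Let $r_k(y)$ be the least second coordinate of a point of $y$ lying over $E_k$.
We have $r_k(gy)=r_k(y)$ if and only if the lowest point of $y$ over $E_k\cup g^{-1}E_k$ lies over $E_k\cap g^{-1}E_k$.
Therefore
\[\mu(\{\, y\mid r_k(gy)\neq r_k(y)\,\})\leq \nu(gE_k\sd E_k)/\nu(E_k).\]
If $(\omega, r_k(y))$ is the lowest point of $y$ over $E_k$, then $r_k(hy)=r_k(y)$ implies $h\omega \in E_k$, and this holds for only finitely many $h\in N$.
The maps $u_k=(r_j)_{j\geq k}$ thus satisfy (1)--(3), where (2) follows from the Borel-Cantelli lemma.
Multiplying $Y$ by a Bernoulli shift of $G$ makes the action free and keeps $N$ ergodic.
\end{proof}

For fixed $k$, the sets $T_k(y)$ partition $Y$, and we call them \textit{tiles}.

\begin{lem}\label{lem-tile}
The following assertions hold as $k\to \infty$:
\begin{enumerate}
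\item[(i)] For a.e.\ $y$, we have $|T_k(y)|\to \infty$.
For any $f\in L^\infty(Y)$, the average of $f$ over $T_k(y)$ converges to $\int f\, d\mu$ for a.e.\ $y$.
\item[(ii)] For any $g\in G$, we have $|gT_k(y)\sd T_k(gy)|/|T_k(y)|\to 0$ in measure.
\end{enumerate}
\end{lem}

\begin{proof}
The tiles $T_k(y)$ increase to $Ny$.
Assertion (i) follows from backward martingale convergence and ergodicity of $N$.
For assertion (ii), set $B=\{\, y\mid u_k(gy)\neq u_k(y)\,\}$, whose measure tends to $0$.
Since $gNy=Ngy$, for $y\not\in B$ we have
\[g(T_k(y)\setminus B)=T_k(gy)\setminus gB.\]
The proportion of $B$ in $T_k(y)$ and the proportion of $gB$ in $T_k(gy)$ both have integral $\mu(B)$, and the assertion follows.
\end{proof}

The size of a tile is only approximately invariant under $G$.
We round it to a number that is exactly invariant on most of the space.

\begin{lem}\label{lem-cap}
Let $0<\alpha <\beta$ and $\delta >0$, and let $F\subset G$ be finite.
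For any large enough $k$, there is a bounded measurable function $s\colon Y\to \N \cup \{ 0\}$, constant on each tile $T_k(y)$, such that:
\begin{itemize}
\item For any $y$, either $s(y)=0$ or $\alpha |T_k(y)|\leq s(y)\leq \beta |T_k(y)|$.
\item The set $\{ s=0\}$ and the sets $\{\, y\mid s(gy)\neq s(y)\,\}$ with $g\in F$ have measure less than $\delta$.
\end{itemize}
\end{lem}

\begin{proof}
Pick $\eta >0$ with $e^\eta \alpha <\beta$.
For $r\in [0, 1)$, let $f_r(y)$ be the largest number of the form $e^{\eta(j+r)}$, $j\in \Z$, not exceeding $\beta |T_k(y)|$.
For fixed $y$, the set of $r$ with $f_r(gy)\neq f_r(y)$ has measure at most $\eta^{-1}\bigl|\log(|T_k(gy)|/|T_k(y)|)\bigr|$.
By Lemma \ref{lem-tile} (ii) and Fubini's theorem, for large $k$ there is an $r$ such that $\mu(\{\, y\mid f_r(gy)\neq f_r(y)\,\})<\delta /3$ for any $g\in F$.
Since $f_r>e^{-\eta}\beta |T_k|$ and $|T_k|\to \infty$, for large $k$ we also have $\lfloor f_r\rfloor \geq \alpha |T_k|$ outside a set of measure less than $\delta /6$.
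Put $s=\lfloor f_r\rfloor$ where $\alpha |T_k|\leq \lfloor f_r\rfloor \leq K$, and $s=0$ elsewhere, with $K$ so large that $\mu(\{ s=0\})<\delta /3$.
\end{proof}

\medskip
\noindent \textbf{Choice of scales.}
Fix non-empty finite sets $F_1\subset F_2\subset \cdots$ exhausting $G$.
Fix numbers $1/2\leq \alpha_1<\beta_1<\alpha_2<\beta_2<\cdots$ converging to $1$, and $\lambda_n>1$ with $\lambda_n\beta_n<\alpha_{n+1}$.
Fix a decreasing sequence of positive numbers $\delta_n$ with
\begin{equation}\label{delta}
9|F_n|\delta_n\Bigl(1+\frac{4}{\lambda_n-1}\Bigr)<2^{-n}.
\end{equation}
We inductively choose $k_1<k_2<\cdots$ and functions $s_n$ such that $s_n$ is as in Lemma \ref{lem-cap} for $\alpha_n$, $\beta_n$, $\delta_n$, $F_n$ and $k=k_n$, and
\[\mu(\{\, y\mid u_{k_n}(gy)\neq u_{k_n}(y)\,\})<\delta_n\quad \textrm{for any } g\in F_n.\]
Any large $k_n$ allows this.
We write $T^n(y)=T_{k_n}(y)$, call this set an \textit{$n$-tile}, and call $s_n(y)$ its \textit{capacity}.
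An $n$-tile of capacity $t>0$ has between $t$ and $2t$ points.

Suppose that $k_n$ and $s_n$ have been chosen.
Let $t$ range over the finitely many positive values that $s_n$ takes on non-null sets, and put
\[p_t=\int_{\{ s_n=t\}}|T^n(y)|^{-1}\, d\mu(y)>0,\quad \textrm{so that}\quad \sum_t tp_t\leq \beta_n.\]
For $k\geq k_n$, let $m_{t, k}(y)$ be the number of $n$-tiles of capacity $t$ in $T_k(y)$.
By Lemma \ref{lem-tile} (i), we have $m_{t, k}/|T_k|\to p_t$ a.e.
Since $\lambda_n\beta_n<\alpha_{n+1}$, we can choose $k_{n+1}$ so large that, outside a set of measure less than $\delta_n/2$, we also have
\begin{equation}\label{count}
\lambda_n\, m_{t, k_{n+1}}(y)\leq \bigl\lfloor \alpha_{n+1}|T^{n+1}(y)|\, p_t/\beta_n\bigr\rfloor \quad \textrm{for any } t.
\end{equation}
This completes the induction.

The map $u_{k_n}$ takes distinct values on the finitely many $n$-tiles in an $(n+1)$-tile.
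Composing it with a sufficiently fine finite partition of its range, we obtain a map $v_n$ into a finite set $V_n$ that separates the $n$-tiles in $T^{n+1}(y)$, for any $y$ outside a set of measure less than $\delta_n/2$.
We call an $(n+1)$-tile \textit{regular} if it has positive capacity, satisfies \eqref{count}, and has its $n$-tiles separated by $v_n$.
Let $Y_n$ be the union of the $n$-tiles of positive capacity contained in regular $(n+1)$-tiles.
We have
\begin{equation}\label{yn}
\mu(Y\setminus Y_n)<3\delta_n.
\end{equation}

\medskip
\noindent \textbf{Placing the tiles.}
The next lemma is the heart of the construction.

\begin{lem}\label{lem-place}
There is a measurable function $o_n\colon Y\to \Z$, constant on $n$-tiles, such that:
\begin{enumerate}
\item[(i)] For $y\in Y_n$, the interval $J_n(y)=[o_n(y), o_n(y)+s_n(y))$ is contained in $[0, s_{n+1}(y))$.
Distinct $n$-tiles of $Y_n$ in the same $(n+1)$-tile have disjoint intervals.
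\item[(ii)] For any $g\in F_n$, we have $\mu(\{\, y\mid o_n(gy)\neq o_n(y)\,\})<2^{-n}$.
\end{enumerate}
\end{lem}

\begin{proof}
For each positive value $s$ of $s_{n+1}$, put $D(s, t)=\lfloor sp_t/\beta_n\rfloor$.
Since $\sum_t tD(s, t)\leq s$, we can fix disjoint integer intervals $J(s, t, i)\subset [0, s)$, for all $t$ and $1\leq i\leq D(s, t)$, with $J(s, t, i)$ of length $t$.
For each pair $(s, t)$, let $(\phi^{s, t}_I)_I$ be the random family of Lemma \ref{lem-hash} for $V_n$, $D(s, t)$ and $\lambda_n$.

By a \textit{cell} we mean the non-empty set $P$ of all points in a regular $(n+1)$-tile at which $s_n$ takes a given positive value $t$.
The cells partition $Y_n$.
Let $s$ be the value of $s_{n+1}$ on $P$, and put $I(P)=v_n(P)$.
Since $s\geq \alpha_{n+1}|T^{n+1}|$ on $P$, inequality \eqref{count} gives $\lambda_n|I(P)|\leq D(s, t)$.
For $y\in P$, let $o_n(y)$ be the left endpoint of
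\[J\bigl(s, t, \phi^{s, t}_{I(P)}(v_n(y))\bigr).\]
Put $o_n=0$ outside $Y_n$.
Assertion (i) holds for any outcome of the random choices.

Fix $g\in F_n$.
Let $B$ be the set of $y$ such that $y\not\in Y_n$, or $gy\not\in Y_n$, or one of $u_{k_n}$, $s_n$, $s_{n+1}$ takes different values at $y$ and $gy$.
Then $\mu(B)<9\delta_n$.
Let $P$ be a cell not contained in $B$.
A cell is determined by its $N$-orbit and the values of $u_{k_{n+1}}$ and $s_n$ on it.
Since $g$ permutes the $N$-orbits, it follows that there is a unique cell $P'$ with
\[g(P\setminus B)=P'\setminus gB,\]
and that the map $P\mapsto P'$ is injective.
The cells $P$ and $P'$ have the same pair $(s, t)$, and $v_n(gy)=v_n(y)$ for $y\not\in B$.
Hence an element of $I(P)\setminus I(P')$ is the label of an $n$-tile contained in $P\cap B$, and an element of $I(P')\setminus I(P)$ is the label of an $n$-tile contained in $P'\cap gB$.
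These tiles have at least $t$ points, so that
\[t\, |I(P)\sd I(P')|\leq |P\cap B|+|P'\cap gB|.\]
If $y\in P\setminus B$ and $o_n(gy)\neq o_n(y)$, then $\phi^{s, t}_{I(P)}$ and $\phi^{s, t}_{I(P')}$ disagree at $v_n(y)$.
Each label is carried by at most $2t$ points of $P$.
By Lemma \ref{lem-hash}, the expected number of such points $y$ is at most
\[\frac{2}{\lambda_n-1}\bigl(|P\cap B|+|P'\cap gB|\bigr).\]
We integrate over $P$, using that $P\mapsto P'$ preserves the measure on cells, and obtain
\[\mathbb{E}\, \mu(\{\, y\mid o_n(gy)\neq o_n(y)\,\})\leq \Bigl(1+\frac{4}{\lambda_n-1}\Bigr)\mu(B).\]
By \eqref{delta}, the sum of these expectations over $g\in F_n$ is less than $2^{-n}$.
Some outcome therefore satisfies assertion (ii).
\end{proof}

\medskip
\noindent \textbf{Construction of the cocycle.}
Choose a measurable set $Y_0$ containing exactly $s_1$ points of each $1$-tile.
Let $a_1$ enumerate these points by $0, \ldots, s_1-1$, and put $a_1=0$ outside $Y_0$.
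Define $a_{n+1}=a_n+o_n$.
By Lemma \ref{lem-place} (ii) and the Borel-Cantelli lemma, the sequence in
\[c(g, y)=\lim_{n\to \infty}\bigl(a_n(gy)-a_n(y)\bigr)\]
is eventually constant for a.e.\ $y$.
This defines a cocycle $c\colon G\times Y\to \Z$.
Set $Y_*=\bigcap_{n\geq 0}Y_n$.
By \eqref{delta} and \eqref{yn}, we have $\mu(Y_*)\geq (1-\delta_1)/2-3\sum_n\delta_n>0$.
For $y\in Y_*$ and $n\geq 1$, put
\[L_n(y)=[-a_n(y),\, s_n(y)-a_n(y))\cap \Z.\]

\begin{lem}\label{lem-int}
For $y\in Y_*$, the intervals $L_n(y)$ increase with $n$ and contain $0$.
If $h\in N$ and $hy\in Y_*$, then $c(h, y)\in L_n(y)$ if and only if $hy\in T^n(y)$.
Moreover, $c(h, y)=0$ only for $h=e$.
\end{lem}

\begin{proof}
We have $0\in L_1(y)$ and $L_n(y)=J_n(y)-a_{n+1}(y)\subset L_{n+1}(y)$.
In particular $0\leq a_n<s_n$ on $Y_*$.
Let $m\geq 1$ be the least integer with $hy\in T^m(y)$.
For $n\geq m$, the functions $o_n$ and $s_n$ agree at $y$ and $hy$, so that $c(h, y)=a_n(hy)-a_n(y)\in L_n(y)$.
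If $m>1$, then $a_m(hy)$ belongs to $J_{m-1}(hy)$, which is disjoint from $J_{m-1}(y)$.
Hence $c(h, y)\not\in L_{m-1}(y)$, and in particular $c(h, y)\neq 0$.
If $m=1$, then $c(h, y)=a_1(hy)-a_1(y)$, which vanishes only if $hy=y$.
\end{proof}

Let $\Sigma =Y\times \Z$ be the skew product by $c$, and let $\Z$ act on it by $\tau(y, j)=(y, j-1)$.
The action of $N\times \Z$ on $\Sigma$ is ergodic.
By Lemma \ref{lem-int}, each set $Y_*\times \{ j\}$ meets each $N$-orbit at most once.
Together these sets meet almost every $N$-orbit.
Thus $N$ has a fundamental domain $D$ containing $W=Y_*\times \{ 0\}$.
Let $\theta \in (0, \infty]$ be the measure of $D$.

We claim that $\theta =1$.
For $y\in Y_*$, the point $\tau^j(y, 0)$ belongs to $NW$ if and only if $j=c(h, y)$ for some $h\in N$ with $hy\in Y_*$.
Lemma \ref{lem-int} therefore gives
\[\frac{|\{\, j\in L_n(y)\mid \tau^j(y, 0)\in NW\,\}|}{|L_n(y)|}=\frac{|T^n(y)\cap Y_*|}{s_n(y)}.\]
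Since $s_n(y)/|T^n(y)|\to 1$, the right hand side converges to $\mu(Y_*)$ by Lemma \ref{lem-tile} (i).
The transformation $\tau$ of $\Sigma /N\simeq D$ is ergodic and measure-preserving, and the intervals $L_n(y)$ contain $0$ and have length tending to infinity.
By the pointwise ergodic theorem for $\tau$ and $\tau^{-1}$, the left hand side converges to $\mu(Y_*)/\theta$, which is read as $0$ if $\theta =\infty$.
The claim follows.

The sets $Y\times \{ 0\}$ and $D$ now have the same measure, and hence are equidecomposable under the ergodic action of $N\times \Z$.
That is, there are measurable maps $f\colon Y\to \Z$ and $h\colon Y\to N$ such that $y\mapsto h(y)(y, f(y))$ is a bijection from $Y$ onto $D$.
The graph of $f$ is then also a fundamental domain for $N$.
Put
\[c'(g, y)=c(g, y)+f(y)-f(gy).\]
An element $h\in N$ moves $(y, f(y)-j)$ into the graph of $f$ exactly when $c'(h, y)=j$.
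Hence $c'(\cdot, y)\colon N\to \Z$ is a bijection for a.e.\ $y$.
By the cocycle identity, $g\mapsto (c'(g, y), q(g))$ is a bijection from $G$ onto $\Z\times \Gamma$, and the formula $(c'(g, y), q(g))\cdot y=gy$ defines a free action of $\Z\times \Gamma$ with the same orbits as $G$.
Condition (a) follows.

\medskip
\noindent \textbf{The remaining implications.}
Assume condition (a), and let $c$ be the $\Z$-component of the cocycle of the orbit equivalence.
In the skew product by $c$, the set $Y\times \{ 0\}$ is a fundamental domain for $N$.
Condition (b) follows.

Condition (b) implies condition (c): partition $G$ into the level sets of $g\mapsto u_k(g^{-1}y)$, with $k$ large.
Conversely, given a random partition $\mathcal{P}$ as in condition (c), let $\Omega$ be the space of pairs $(\mathcal{P}, B)$ with $B$ a piece of $\mathcal{P}$.
Integrating the counting measure on the pieces gives a $G$-invariant measure $\nu$ on $\Omega$.
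The set $E=\{\, (\mathcal{P}, B)\mid e\in B\,\}$ is $N$-transient, has measure $1$, and satisfies $\nu(gE\sd E)<2\varepsilon$ for $g\in F$.
A countable disjoint union of such spaces gives condition (b).

We next deduce condition (d) from conditions (a) and (b).
The cocycle $\chi$ is defined by $\chi(\gamma, y)y=(0, \gamma)y$.
With the notation of Lemma \ref{lem-label}, let $p_k^y$ be the uniform probability measure on $\{\, h\in N\mid hy\in T_k(y)\,\}$, and put $p_k=\int p_k^y\, d\mu(y)$.
By Lemma \ref{lem-tile} (ii), $(p_k)_k$ is asymptotically invariant in $\ell^1(N)$ under conjugation by $G$.
If $hy\in T_k(y)$, then $p_k^{hy}$ is the right translate of $p_k^y$ by $h^{-1}$, so that $(p_k)_k$ is also asymptotically invariant under right translation by $N$.
Any weak${}^*$ cluster point is thus a mean invariant under $G\ltimes N$.

Finally, assume condition (d).
The group $G\ltimes N$ acts on $N$ by the maps $h\mapsto g_1hg_2^{-1}$ with $q(g_1)=q(g_2)$.
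Let $(\Phi_k)_k$ be a F\o lner sequence for this action, and let $G$ act on $X\times N$ by
\[g(x, h)=\bigl(q(g)x,\ gh\chi(q(g), x)^{-1}\bigr).\]
The set $X\times \{ e\}$ is a fundamental domain for $N$, and $(X\times \Phi_k)_k$ is a F\o lner sequence by dominated convergence.
Condition (b) follows, and Theorem \ref{thm-main} is proved.

\begin{proof}[Proof of Corollary \ref{cor}]
In condition (d), we may assume that $\Gamma \act X$ is free and ergodic, after multiplying by a Bernoulli shift and passing to an ergodic component.
If $N$ is central, then the action $G\ltimes N\act N$ is amenable.
Write $\chi(\gamma, x)$ as the product of a fixed lift of $\gamma$ and an element of $N$.
The cocycle identity for $\chi$ then says precisely that the 2-cocycle of the extension is a coboundary on $\calr$.
In that case, take an ergodic, free and p.m.p.\ action $N\act X'$.
The action of $G$ on $X\times X'$ given by $g(x, x')=(q(g)x, g\chi(q(g), x)^{-1}x')$ is free and generates $\calr \times \calr_0$.
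Assertion (i) follows.

For assertion (ii), we only need the cocycle $\chi$.
If the sequence splits, take a splitting homomorphism.
If $\Gamma \act X$ has a treeing, orient it, lift the element of $\Gamma$ attached to each edge to $G$, and extend along paths.
\end{proof}

\section{Proof of Theorem \ref{thm-me}}\label{sec-me}

A \textit{coupling} of two countable groups is a $\sigma$-finite measure space with commuting measure-preserving actions of them, each having a fundamental domain of finite measure.
The groups are \textit{measure equivalent} if a coupling exists.
This is the case if they have free p.m.p.\ actions with the same orbits, so that the ``if'' parts of Theorem \ref{thm-me} follow from Theorem \ref{thm-main}.
For assertion (ii), recall that the map $\Mod(S)\to M$ has finite kernel and image of finite index.

We use the following facts on bounded cohomology with coefficients in separable unitary representations.
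\begin{itemize}
\item If $\Lambda$ is acylindrically hyperbolic, then $H_b^2(\Lambda, \ell^2(\Lambda))\neq 0$ (\cite{ham}, \cite{ho}, \cite{osin}).
\item Induction through a coupling is injective on $H_b^2$ (\cite[Section 4]{ms}).
\item If $N$ is an amenable normal subgroup of $G$, then $H_b^2(G, \mathcal{H})\simeq H_b^2(G/N, \mathcal{H}^N)$ (\cite[Section 3]{ms}).
\end{itemize}
The argument of the next lemma is that of Monod-Shalom \cite{ms}.

\begin{lem}\label{lem-ms}
Let $\Sigma$ be a coupling of $G$ and $\Z\times \Lambda$, where $\Lambda$ is acylindrically hyperbolic, and let $N$ be an amenable normal subgroup of $G$.
Let $\bar{\Sigma}$ be the space of ergodic components for $N\times \Z$, and let $\bar{m}$ be the push-forward to $\bar{\Sigma}$ of the measure on $\Sigma /\Z$.
Then $\bar{m}$ is $\sigma$-finite, and there is a $\Lambda$-equivariant measurable map $\Theta$ from $\bar{\Sigma}$ into the set of non-empty finite subsets of $\Lambda$.
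If $\Lambda$ is torsion-free, then it has a fundamental domain of finite $\bar{m}$-measure in $\bar{\Sigma}$.
\end{lem}

\begin{proof}
The essential union of the $N$-invariant subsets of finite measure in $\Sigma /\Z$ is invariant under $G\times \Lambda$.
Suppose that its complement is not null.
It then has the form $\Sigma'/\Z$ for a coupling $\Sigma'\subset \Sigma$.
The representation of $G$ induced through $\Sigma'$ from the representation $\ell^2(\Lambda)$ of $\Z\times \Lambda$ is $L^2(\Sigma'/\Z)$.
By the three facts above, it has a non-zero $N$-invariant vector, a contradiction.
Thus $\bar{m}$ is $\sigma$-finite.

Let $f$ be the conditional expectation, onto $\bar{\Sigma}$, of the indicator function of a fundamental domain for $\Lambda$ in $\Sigma /\Z$.
Then $f$ is integrable and $\sum_{\lambda \in \Lambda}f(\lambda^{-1}\xi)=1$ for a.e.\ $\xi \in \bar{\Sigma}$.
Define $\Theta(\xi)$ as the set of $\lambda$ at which $f(\lambda^{-1}\xi)$ is maximal.
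A torsion-free group acts freely on its non-empty finite subsets.
In that case, the preimage under $\Theta$ of a set of orbit representatives is a fundamental domain, and its measure is $\int f\, d\bar{m}<\infty$.
\end{proof}

\begin{lem}\label{lem-conv}
In Lemma \ref{lem-ms}, the action $G\act \Sigma /\Lambda$ satisfies condition {\rm (b)} of Theorem \ref{thm-main}.
\end{lem}

\begin{proof}
The group $\Z$ has a fundamental domain of finite measure in $\Sigma /\Lambda$ and commutes with $G$.
This action of $G$ is therefore a skew product, and has a F\o lner sequence.
We show that any set $E\subset \Sigma /\Lambda$ of finite measure is $N$-transient.
Regard $\Theta$ as an $N$-invariant map on $\Sigma$, and for $l\in \N$ set
\[\Sigma_l=\{\, \xi \in \Sigma \mid e\in \Theta(\xi),\ |\Theta(\xi)|=l\,\}.\]
These sets are $N$-invariant, the map $\Sigma_l\to \Sigma /\Lambda$ is $l$-to-one onto its image, and the images cover $\Sigma /\Lambda$.
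The preimage of $E$ in $\Sigma_l$ has finite measure.
It is $N$-transient because $N$ has a fundamental domain in $\Sigma$.
Hence so is $E$.
\end{proof}

Assertion (i) of Theorem \ref{thm-me} follows.
For assertion (ii), fix a torsion-free finite index subgroup $\Lambda$ of $\Mod(S)$.
It is acylindrically hyperbolic (\cite{osin}), and we identify it with a finite index subgroup of $M$.
We use two theorems.
\begin{itemize}
\item Any non-trivial element of $M$ has infinitely many conjugates under $\Lambda$.
Any self-coupling of $\Lambda$ admits a $(\Lambda \times \Lambda)$-equivariant measurable map into $M$, where $\Lambda \times \Lambda$ acts on $M$ by left and right multiplication (\cite{kida-mcg}).
\item Let $\pi \colon L\to M$ be a homomorphism of countable groups such that any non-trivial element of $M$ has infinitely many conjugates under $\pi(L)$.
Suppose that any self-coupling of $L$ admits a $(\pi \times \pi)$-equivariant measurable map into $M$.
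Then for any coupling $\Sigma$ of $L$ and a countable group $G$, there are a homomorphism $\rho \colon G\to M$ and a measurable map $\Phi \colon \Sigma \to M$ with $\Phi(lg\xi)=\pi(l)\Phi(\xi)\rho(g)^{-1}$ (\cite[Theorem 3.5]{kida-ama}, following \cite{furman} and \cite{ms}).
\end{itemize}

Put $L=\Z\times \Lambda$ and let $\pi$ be the projection onto $\Lambda$.
Given a self-coupling of $L$, let $\bar{\Sigma}$ be its space of ergodic components for $\Z\times \Z$.
Applying Lemma \ref{lem-ms} on both sides, we obtain two equivalent $\sigma$-finite measures on $\bar{\Sigma}$, invariant under $\Lambda \times \Lambda$.
Each copy of $\Lambda$ has a fundamental domain that has finite measure for one of them.
The Radon-Nikodym derivative of the two measures is invariant.
Cutting $\bar{\Sigma}$ into invariant sets on which it is bounded away from $0$ and $\infty$, we write $\bar{\Sigma}$ as a countable disjoint union of self-couplings of $\Lambda$.
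The first theorem then shows that the second applies to $\pi$.

Let $\Sigma$ be a coupling of $L$ and $G$, and take $\rho$ and $\Phi$ as above.
Put $N=\ker \rho$ and $\Sigma_a=\Phi^{-1}(a)$ for $a\in M$, and fix $a$ with $\Sigma_a$ non-null.
The set $\Sigma_a$ is invariant under $\Z\times N$, and the natural maps $\Sigma_a/\Z\to \Sigma /L$ and $\Sigma_a/N\to \Sigma /G$ are injective.
Hence $\Sigma_a$ is a coupling of $\Z$ and $N$, so that $N$ is infinite and amenable.
The images in $\Sigma /G$ of the sets $\Sigma_{\lambda a}=\lambda \Sigma_a$, $\lambda \in \Lambda$, have the same positive measure, and are disjoint for distinct cosets $\lambda a\rho(G)$.
There are thus only finitely many such cosets, and $\Gamma =\rho(G)$ has finite index in $M$.
Lemma \ref{lem-conv} completes the proof of Theorem \ref{thm-me}.

\section{Proof of Theorem \ref{thm-hil}}\label{sec-hil}

We prove assertion (i).
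Fix $t>0$ and write $8t\psi(g)=\Vert b(g)\Vert^2$ for a 1-cocycle $b$ of an orthogonal representation.
The associated Gaussian action (\cite{aim}) is a non-singular action of $G$ on a probability space $(\Omega_0, \nu_0)$ such that $D_g=d(g\nu_0)/d\nu_0$ satisfies
\[\int \sqrt{D_g}\, d\nu_0=e^{-\Vert b(g)\Vert^2/8}=e^{-t\psi(g)}.\]
Its Maharam extension is a measure-preserving action on $(\Omega, \nu)=\Omega_0\times (0, \infty)$ that sends $E=\Omega_0\times (0, 1)$ to $gE=\{\, (\omega, r)\mid r<D_g(\omega)\,\}$.
We have
\[\nu(gE\cap E)=\int \min(D_g, 1)\, d\nu_0\leq e^{-t\psi(g)},\qquad \nu(gE\sd E)=\Vert D_g-1\Vert_1\leq 2\sqrt{2-2e^{-t\psi(g)}}.\]
The first inequality shows that $\sum_{h\in N}1_E(h\omega)$ is integrable on $E$, and hence that $E$ is $N$-transient.
By the second, the disjoint union of these actions over $t=1/k$, $k\in\N$, satisfies condition (b).

For the other two assertions, we use a device from the proof of the Haagerup property for the universal cover of $SU(n, 1)$ (\cite[Chapter 4]{ccjjv}).
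Let $\Psi$ be a complex function on a group such that $\Psi(e)=0$ and
\begin{equation}\label{psi}
\Psi(g^{-1}h)=\overline{\Psi(g)}+\Psi(h)-\kappa(g, h)
\end{equation}
for some positive definite kernel $\kappa$.
Then $e^{-t\Psi}$ is positive definite for any $t>0$.
In particular $\mathrm{Re}\, \Psi \geq 0$, and
\[\psi =\mathrm{Re}\sqrt{\Psi}=\frac{1}{2\sqrt{\pi}}\int_0^\infty \bigl(1-\mathrm{Re}\, e^{-t\Psi}\bigr)t^{-3/2}\, dt\]
is conditionally negative definite.
If $\Psi(g)=ir$ with $r$ real, then $\psi(g)=\sqrt{|r|/2}$.

In assertion (ii), we regard $b$ and $\pi$ as defined on $G$.
The assumption gives a function $\varphi \colon G\to \R$ that is the identity on $N=\Z$ and satisfies
\[\varphi(gh)=\varphi(g)+\varphi(h)+\mathrm{Im}\langle b(g), \pi(g)b(h)\rangle.\]
Hence $\varphi(g^{-1}h)=\varphi(h)-\varphi(g)-\mathrm{Im}\langle b(g), b(h)\rangle$.
The function $\Psi =\Vert b\Vert^2/2+i\varphi$ therefore satisfies \eqref{psi} with $\kappa(g, h)=\langle b(g), b(h)\rangle$.
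We have $\psi(j)=\sqrt{|j|/2}$ for $j\in N$, and assertion (i) applies.

We prove assertion (iii).
Let $SU(n, 1)$ preserve the form $v_0\bar{w}_0-\sum_{j\geq 1}v_j\bar{w}_j$.
Write the first column of $g\in SU(n, 1)$ as $a(g)(1, \zeta_g)$, where $|a(g)|\geq 1$ and $\zeta_g$ lies in the open unit ball of $\mathbb{C}^n$.
Then
\[a(g^{-1}h)=\overline{a(g)}\, a(h)\bigl(1-\langle \zeta_h, \zeta_g\rangle\bigr).\]
On the universal cover, the continuous logarithm $\Psi =\log a$ with $\Psi(e)=0$ thus satisfies \eqref{psi} with $\kappa(g, h)=\sum_{m\geq 1}\langle \zeta_h, \zeta_g\rangle^m/m$.
The center of the universal cover is virtually infinite cyclic.
On it, $\Psi$ is a homomorphism into $i\R$, and it takes the value $2\pi i$ on the class of the loop $\mathrm{diag}(e^{ir}, e^{-ir}, 1, \ldots, 1)$, $0\leq r\leq 2\pi$.
Hence $e^{-t\psi}$ is summable over the center for any $t>0$.

Suppose that the condition on simple factors holds.
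Then $H$ is covered by the direct product $H'$ of a semisimple group with finite center and universal covers of groups $SU(n_j, 1)$.
The preimage $G'$ of $G$ is an extension of $\Gamma$ by the center of $H'$.
Assertion (i) applies to $G'$, with the sum of the above functions $\psi$.
The cocycle in condition (d) for $G'$ projects to one for $G$, and the extension \eqref{ext} is measurably trivial.

Suppose next that some simple factor has infinite center $C$ and is not locally isomorphic to any $SU(n, 1)$.
This factor has property (T) (\cite[Section 3.5]{bhv}).
If a unitary representation of $G$ has almost invariant vectors, then so does the representation of $H$ induced from it, which therefore has a non-zero $C$-invariant vector.
Since $C$ is central, the original representation has one as well.
If \eqref{ext} were measurably trivial, we could apply this to $L^2(Y\times \Z)$ for the skew product in Section \ref{sec-main}.
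This is impossible, because the infinite group $C$ has a fundamental domain in $Y\times \Z$.

\section{Proof of Theorem \ref{thm-q}}\label{sec-q}

Put $A=\bigoplus_\N \Z/2\Z$ and $K=\prod_\N \Z/2\Z$.
For $x, x'\in K$, at least one of which is in $A$, set $\langle x, x'\rangle =\sum_jx_jx'_j\in \Z/2\Z$.
By \cite[Appendix A]{ktd}, there is a countable group $E$ with property (T) whose center is $A$.
Put $\Lambda =E/A$.
Fix a section $\mathsf{s}\colon \Lambda \to E$ with $\mathsf{s}(e)=e$, and define $\rho(\gamma, \delta)\in A$ by $\mathsf{s}(\gamma)\mathsf{s}(\delta)=\rho(\gamma, \delta)\mathsf{s}(\gamma \delta)$.

\medskip
\noindent \textbf{Construction of the 2-cocycle.}
Let $X$ be the space of maps $y\colon E\to K$ with $y(e)=0$ and $y(ga)=y(g)+a$ for $g\in E$ and $a\in A$.
It is a coset of a compact subgroup of $K^E$.
The formula $(gy)(h)=y(hg)-y(g)$ defines an affine action of $\Lambda$ on $X$, which preserves the Haar measure.
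The map $w(\gamma, y)=y(\mathsf{s}(\gamma))$ satisfies
\begin{equation}\label{w}
w(\gamma, \delta y)+w(\delta, y)=\rho(\gamma, \delta)+w(\gamma \delta, y).
\end{equation}
Multiplying by a Bernoulli shift and passing to an ergodic component, we may assume that $\Lambda \act X$ is free and ergodic.
Let $\calr$ be the orbit equivalence relation of the product action $A\times \Lambda \act K\times X$.
It is ergodic and stable.

Consider a composable pair $(g, h)$ in $\calr$, where $h$ is given by $(b, \delta)\in A\times \Lambda$ and has source $(x, y)$, and $g$ is given by $(a, \gamma)$.
Define
\[\sigma(g, h)=\langle x, \rho(\gamma, \delta)\rangle +\langle b, w(\gamma, \delta y)\rangle.\]
For $m\in \N$, put $f_m(h)=\sum_{j\leq m}x_jw(\delta, y)_j$.
By \eqref{w}, we have $\sigma(g, h)=f_m(g)+f_m(h)-f_m(gh)$ for all large $m$.
Hence $\sigma$ is a 2-cocycle.
It vanishes if $g$ or $h$ is a unit.

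\medskip
\noindent \textbf{Non-stability.}
A p.m.p.\ action of $\calr$ is a p.m.p.\ extension $(Z, \zeta)$ of the action $A\times \Lambda \act K\times X$.
Let $x\colon Z\to K$ be the projection.
The central extension in question is the groupoid $\calg =\tilde{\calr}\times \Z/2\Z$ with the product $(g, i)(h, j)=(gh, i+j+\sigma(g, h))$.
We regard an element $U$ of its full group $[\calg]$ as a map assigning to $z\in Z$ an element of $\calg$ with source $z$, and denote the range of this element by $U^\circ z$.
By the definition of $\sigma$, the formula
\[\iota(a\mathsf{s}(\gamma))(z)=\bigl((\gamma z, z),\ \langle x(z), a\rangle\bigr)\quad (a\in A,\ \gamma \in \Lambda)\]
defines a homomorphism $\iota \colon E\to [\calg]$.

Suppose that $\calg \simeq \calg \times \calr_0$.
The coordinate flips of $\calr_0$ then give elements $U_n\in [\calg]$ and sets $B_n\subset Z$ such that $U_n^\circ B_n=Z\setminus B_n$, and for any $V\in [\calg]$,
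\[\zeta(\{ U_nV\neq VU_n\})\to 0\quad \textrm{and}\quad \zeta(V^\circ B_n\sd B_n)\to 0.\]
We apply property (T) to the conjugation representation of $E$ on $L^2(\calg)$ and to its representation on $L^2(Z)$.
It follows that
\[\varepsilon_n=\sup_{g\in E}\zeta(\{ U_n\iota(g)\neq \iota(g)U_n\})\to 0,\]
and that there are $\Lambda$-invariant sets $B_n'$ with $\zeta(B_n\sd B_n')\to 0$.

For $a\in A$, the elements $U_n\iota(a)$ and $\iota(a)U_n$ differ at $z$ exactly when $\langle x(U_n^\circ z)-x(z), a\rangle \neq 0$.
Averaging over $a\in \bigoplus_1^m\Z/2\Z$ and letting $m\to \infty$, we obtain
\[\zeta(\{\, z\mid x(U_n^\circ z)\neq x(z)\,\})\leq 2\varepsilon_n.\]
Since $A$ acts on $K$ freely, the equation $x(U_n^\circ z)=x(z)$ implies $U_n^\circ z\in \Lambda z$.
Therefore $\zeta(U_n^\circ B_n'\sd B_n')\to 0$.
This contradicts $\zeta(U_n^\circ B_n\sd B_n)=1$, and Theorem \ref{thm-q} follows.

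\begin{thebibliography}{99}

\bibitem{aim} Y. Arano, Y. Isono and A. Marrakchi, Ergodic theory of affine isometric actions on Hilbert spaces, \textit{Geom. Funct. Anal.} \textbf{31} (2021).

\bibitem{bhv} B. Bekka, P. de la Harpe and A. Valette, \textit{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.

\bibitem{bkptw} A. Berger, W. Kuszmaul, A. Polak, J. Tidor and N. Wein, Memoryless worker-task assignment with polylogarithmic switching cost, in \textit{Proceedings of ICALP 2022}.

\bibitem{broder} A. Z. Broder, On the resemblance and containment of documents, in \textit{Compression and Complexity of Sequences}, IEEE, 1997.

\bibitem{ccjjv} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg and A. Valette, \textit{Groups with the Haagerup property}, Progr. Math. 197, Birkh\"auser, 2001.

\bibitem{dt} K. Das and R. Tessera, Integrable measure equivalence and the central extension of surface groups, arXiv:1405.2667.

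\bibitem{dye} H. A. Dye, On groups of measure preserving transformations. I, \textit{Amer. J. Math.} \textbf{81} (1959).

\bibitem{fsz} J. Feldman, C. E. Sutherland and R. J. Zimmer, Subrelations of ergodic equivalence relations, \textit{Ergodic Theory Dynam. Systems} \textbf{9} (1989).

\bibitem{furman} A. Furman, Gromov's measure equivalence and rigidity of higher rank lattices, \textit{Ann. of Math.} \textbf{150} (1999).

\bibitem{ham} U. Hamenst\"adt, Bounded cohomology and isometry groups of hyperbolic spaces, \textit{J. Eur. Math. Soc.} \textbf{10} (2008).

\bibitem{ho} M. Hull and D. Osin, Induced quasicocycles on groups with hyperbolically embedded subgroups, \textit{Algebr. Geom. Topol.} \textbf{13} (2013).

\bibitem{js} V. F. R. Jones and K. Schmidt, Asymptotically invariant sequences and approximate finiteness, \textit{Amer. J. Math.} \textbf{109} (1987).

\bibitem{jmms} K. Juschenko, N. Matte Bon, N. Monod and M. de la Salle, Extensive amenability and an application to interval exchanges, \textit{Ergodic Theory Dynam. Systems} \textbf{38} (2018).

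\bibitem{kida-mcg} Y. Kida, Measure equivalence rigidity of the mapping class group, \textit{Ann. of Math.} \textbf{171} (2010).

\bibitem{kida-ama} Y. Kida, Rigidity of amalgamated free products in measure equivalence, \textit{J. Topol.} \textbf{4} (2011).

\bibitem{kida-srt} Y. Kida, Stable actions of central extensions and relative property (T), \textit{Israel J. Math.} \textbf{207} (2015).

\bibitem{kida-sp} Y. Kida, Splitting in orbit equivalence, treeable groups, and the Haagerup property, arXiv:1403.0688.

\bibitem{kida-sce} Y. Kida, Stable actions and central extensions, arXiv:1604.04756.

\bibitem{ktd} Y. Kida and R. Tucker-Drob, Groups with infinite FC-center have the Schmidt property, arXiv:1901.08735.

\bibitem{ms} N. Monod and Y. Shalom, Orbit equivalence rigidity and bounded cohomology, \textit{Ann. of Math.} \textbf{164} (2006).

\bibitem{ow} D. S. Ornstein and B. Weiss, Ergodic theory of amenable group actions. I. The Rohlin lemma, \textit{Bull. Amer. Math. Soc.} \textbf{2} (1980).

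\bibitem{osin} D. Osin, Acylindrically hyperbolic groups, \textit{Trans. Amer. Math. Soc.} \textbf{368} (2016).

\bibitem{st} M. Stover and D. Toledo, Residual finiteness for central extensions of arithmetic lattices in $\mathrm{PU}(n,1)$, \textit{Michigan Math. J.} \textbf{72} (2022).

\bibitem{td} R. Tucker-Drob, Invariant means and the structure of inner amenable groups, arXiv:1407.7474.

\end{thebibliography}

\end{document}
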